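\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\bar\eta}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Av}{\operatorname{Av}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Lee--Huang--Yang law for XXZ ferromagnets]{On the Lee--Huang--Yang law for easy-plane quantum ferromagnets at fixed spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

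\begin{abstract}
We consider the spin $S$ Heisenberg ferromagnet on $\Z^d$, $d\le 3$, with finite range exchange and an easy-plane anisotropy of strength $\lambda$. We prove that spin-wave theory gives the exact leading singularity of the ground state energy per site as $\lambda\downarrow0$. The spin and the magnetization are fixed, and the thermodynamic limit is taken first.

The singular term is of order $\lambda^{3/2}$, $\lambda^2\log(1/\lambda)$ and $\lambda^{5/2}$ in dimensions one, two and three, with explicit universal coefficients. For $d=3$ and $S=1/2$ this is a Lee--Huang--Yang formula for hard-core lattice bosons at any filling in $(0,1)$. As a consequence we obtain the non-analytic term, predicted by fluctuating hydrodynamics, in the large deviations of the activity of the symmetric exclusion process.
\end{abstract}

\maketitle

\section{Introduction}

This article determines the zero-point energy of spin waves in a weakly anisotropic quantum ferromagnet, at fixed spin and in infinite volume. The question arises in three settings.

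First, spin-wave theory is formally an expansion in $1/S$, although it is routinely applied to ground states with $S=1/2$. One would like to know when its predictions are exact at fixed $S$.

Second, the same model is a Bose gas with a hard core. The known proofs of the Lee--Huang--Yang formula require the gas to be dilute or the potential to be soft, and here neither is the case.

Third, the ground state energy is a large deviation functional of the symmetric exclusion process, for which a dimension dependent singularity has been predicted.

We discuss these settings in turn, and then describe the results.

\subsection{Spin waves at fixed spin}
The basic example is the XXZ model
\begin{equation}\label{xxz}
-\sum_{\{x,y\}:\,|x-y|=1}\big(S^1_xS^1_y+S^2_xS^2_y+\Delta\,S^3_xS^3_y\big).
\end{equation}
At $\Delta=1$, fully aligned product states are ground states. For $\Delta<1$ the theory of Holstein and Primakoff \cite{HP} replaces \eqref{xxz} by a quadratic boson Hamiltonian. Its zero-point energy has a term of order $(1-\Delta)^{1+d/2}$, with a logarithm when $d$ is even. Since the model at $\Delta=1$ has no gap, ordinary perturbation theory does not produce this term.

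For $d=1$ and $S=1/2$ the energy is known from the Bethe ansatz \cite{YY}. There is no such solution for larger spin or dimension, where spin-wave predictions have been tested numerically (cf.\ \cite{Ber}). Rigorous work at fixed spin has concentrated on the isotropic ferromagnet at low temperature, where the spin waves are thermal excitations of an explicit ground state. See \cite{CGS}, \cite{NS}, \cite{Kl} for the free energy and \cite{OA} for the magnetization. When $\Delta<1$ the spin waves are present in the ground state, which is itself unknown.

\subsection{The Lee--Huang--Yang formula}
For a dilute Bose gas in $\R^3$ with density $\rho$ and scattering length $a$, the energy per unit volume is \cite{LHY}
\begin{equation}\label{lhy}
4\pi a\rho^2+\frac{\theta^{5/2}}{30\pi^2}+\cdots,\qquad \theta=16\pi a\rho .
\end{equation}
The upper bound is due to Yau and Yin \cite{YaY} and, for hard spheres, to Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BBCOS}. The lower bound is due to Fournais and Solovej \cite{FS1}, \cite{FS2}. Giuliani and Seiringer \cite{GS} treated high density with a weak exponential potential. On lattices, the leading term for the dilute Bose--Hubbard gas is obtained in \cite{MNW}.

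When $S=1/2$, \eqref{xxz} describes hard-core bosons with a nearest-neighbor attraction. The repulsion and the attraction are both of order one, and so is the density. The interaction is weak only in the sense that the two nearly cancel at long wavelengths.

\subsection{Activity of the exclusion process}\label{act_sub}
Let $\Psi(s)$ be the scaled cumulant generating function, per site, of the number of jumps in the symmetric simple exclusion process at density $\rho$. Appert-Rolland, Derrida, Lecomte and van Wijland \cite[(57)]{ADLW} found from the Bethe ansatz that in $d=1$
\begin{equation}\label{adlw}
\Psi(s)\approx 2\rho(1-\rho)s+\frac{2^{7/2}}{3\pi}\big(\rho(1-\rho)s\big)^{3/2},\qquad s\downarrow 0 .
\end{equation}
(Their $s$ has the opposite sign.) Jack, Thompson and Sollich \cite{JTS} predicted from fluctuating hydrodynamics that in dimension $d$ the mean activity $\Psi'(s)$ has a singular part of order $s^{d/2}$, with logarithmic corrections for even $d$. These computations are made on the diffusive scale. Sending the volume to infinity at fixed $s$ requires estimates which are uniform in the volume. In $d=3$ one must also identify the larger, regular term of order $s^2$ exactly, and this term depends on the lattice.

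\subsection{Sketch of main results}
Theorem \ref{main} gives the ground state energy per site up to an error $O(\lambda^{1+d/2+1/40})$, where $\lambda$ is the strength of the anisotropy. It holds for $d\le3$, every spin, every magnetization in $(-S,S)$, and general finite range couplings. The energy is the sum of the classical energy, a Bogoliubov integral, and a term of order $\lambda^2$ determined by a two-magnon problem. In $d=3$ the singular term has exactly the form \eqref{lhy} (Corollary \ref{cor1}). Corollary \ref{cor2} gives \eqref{adlw} and, in integrated form, the prediction of \cite{JTS} for $d=2,3$. To our knowledge, the singular term had been established only for the integrable chain.

The proof uses neither boson operators nor localization to boxes. We write the Hamiltonian as an exclusion generator plus a potential, as in \cite{To}, and complete a square around a pair wave function of Reatto--Chester type \cite{RC}. The result would be the Bogoliubov energy if the mobility of each bond could be replaced by its mean. Replacements of this kind are called Boltzmann--Gibbs principles \cite{BR}, and quantitative versions are the main tool in derivations of the stochastic Burgers equation \cite{GJ}, \cite{GJS}.

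We prove a static version for the ground state. In $d=3$ the kinetic energy is of order $\lambda^2$, too large to control the replacement, so we control it by the completed square instead. Regions of atypical density are handled by truncating the smoothed density. A maximum principle shows that the main effect of this truncation has a favorable sign.

The model and results are stated in Section \ref{results}, and the proofs are given in Section \ref{proofs}.

\section{Models and Results}\label{results}

We first fix the Hamiltonian and the constants that enter the expansion.

\subsection{Notation and Assumptions}
Let $d\in\{1,2,3\}$, $S\in\{\frac12,1,\frac32,\dots\}$, $n=2S$ and $\Lambda=(\Z/L\Z)^d$. Let $J,K:\Z^d\to\R$ be even and finitely supported, with $J(0)=K(0)=0$. We assume:
\begin{itemize}
\item[(FM)] $J\ge0$, and $J(z)>0$ when $|z|=1$.
\item[(EP)] $K_0:=\sum_zK(z)>0$.
\end{itemize}
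The individual values of $K$ may have either sign. With spin $S$ operators $\mathbf S_x=(S^1_x,S^2_x,S^3_x)$, define
\begin{equation}\label{ham}
\cH=\frac1{2S}\sum_{x,y\in\Lambda}J(x-y)\big(S^2-\mathbf S_x\cdot\mathbf S_y\big)+\frac\lambda2\sum_{x,y\in\Lambda}K(x-y)S^3_xS^3_y .
\end{equation}
If $J(z)=K(z)=1(|z|=1)$, then $S\cH$ is \eqref{xxz} with $\Delta=1-S\lambda$, up to a constant.

Let $E_L(\lambda,M)$ be the lowest eigenvalue of $\cH$ in the sector $\sum_xS^3_x=M$, and set
$$e(\lambda,m)=\lim_{L\to\infty,\ M/L^d\to m}L^{-d}E_L(\lambda,M).$$
By the usual subadditivity argument (cf.\ \cite{Ru}), this limit exists for $m\in[-S,S]$ and is convex and continuous in $m$.

Write $\hat f(k)=\sum_zf(z)e^{-ik\cdot z}$. An integral sign without a domain denotes the normalized integral over $k\in[-\pi,\pi]^d$. The magnon dispersion is
$$\omega(k)=\sum_zJ(z)(1-\cos k\cdot z)=k\cdot Ak+O(|k|^4),\qquad A=\frac12\sum_zJ(z)\,zz^{T},$$
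and $\omega(k)\ge c|k|^2$ by (FM). Define
$$\chi=\frac{S^2-m^2}{2S},\qquad \theta=2\lambda\chi K_0,\qquad I(\theta)=\frac12\int\Big(\sqrt{\omega^2+\theta\omega}-\omega-\frac\theta2\Big).$$

The interaction between two magnons (cf.\ \cite{Dy}) changes $K$ into an effective coupling $K_*$, which is found by solving a finite linear system.

\begin{lemma}\label{twobody}
There is a unique even function $b$ on the support of $J$ such that $\sum_zJ(z)b_z=0$ and, with $K_*(z):=K(z)-\frac2nJ(z)b_z$,
\begin{equation}\label{beq}
b_z=\int(1-\cos k\cdot z)\frac{\hat K_*}{2\omega}.
\end{equation}
\end{lemma}

\begin{proof}
If $\sum Jb=0$, then $\hat K_*=\hat K+\frac2n\sum_zJ(z)b_z(1-\cos k\cdot z)$. So \eqref{beq} reads $b=b^0+n^{-1}Mb$, where
$$b^0_z=\int(1-\cos k\cdot z)\frac{\hat K}{2\omega},\qquad M_{zz'}=J(z')\int\frac{(1-\cos k\cdot z)(1-\cos k\cdot z')}{\omega}.$$
The matrix $M$ is stochastic, has positive entries, and has $J$ as an invariant measure. Hence $1-n^{-1}M$ is invertible on $\{b:\sum Jb=0\}$. This space contains $b^0$, because $\int\hat K=K(0)=0$. The solution is even since $b^0$ and $Mb$ are.
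\end{proof}

Both $\hat K$ and $\hat K_*$ are even and equal $K_0$ at $k=0$. Thus the integrand in
$$Q=\int\frac{\hat K\hat K_*-K_0^2}{4\omega}$$
is bounded. By \eqref{beq} and the formula for $\hat K_*-\hat K$ in the last proof,
\begin{equation}\label{Qalt}
Q=\int\frac{\hat K_*^2-K_0^2}{4\omega}-\frac1n\sum_zJ(z)b_z^2 .
\end{equation}

\subsection{Results}

\begin{theorem}\label{main}
Assume {\rm(FM)} and {\rm(EP)}. As $\lambda\downarrow0$, uniformly for $m$ in compact subsets of $(-S,S)$,
$$e(\lambda,m)=\frac12\lambda K_0m^2+I(\theta)-\lambda^2\chi^2Q+O\big(\lambda^{1+\frac d2+\frac1{40}}\big).$$
\end{theorem}

Expanding the integral gives the singular terms.

\begin{corollary}\label{cor1}
In the same setting, $e(\lambda,m)-\frac12\lambda K_0m^2$ equals
\begin{align*}
&-\frac{\theta^{3/2}}{6\pi\sqrt{\det A}}+O\big(\lambda^{\frac32+\frac1{40}}\big)&&\text{if }d=1,\\
&-\frac{\theta^2\log(1/\theta)}{64\pi\sqrt{\det A}}+O(\lambda^2)&&\text{if }d=2,\\
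&-\lambda^2\chi^2\int\frac{\hat K\hat K_*}{4\omega}+\frac{\theta^{5/2}}{30\pi^2\sqrt{\det A}}+O\big(\lambda^{\frac52+\frac1{40}}\big)&&\text{if }d=3.
\end{align*}
\end{corollary}

\begin{remark}
The singular term is universal: it depends on the model only through $A$ and $\theta$. The term of order $\lambda^2$, which Theorem \ref{main} determines also in $d=2$, is not. Linear spin-wave theory gives this term with $K$ in place of $K_*$. For the model \eqref{xxz}, cubic symmetry forces $b^0$ to be constant, hence zero. Then $K_*=K$, and linear spin-wave theory is correct to the full accuracy of Theorem \ref{main}, for every $S$.

The exponent $1/40$ is not meant to be optimal. Long-range order is neither assumed nor proved.
\end{remark}

Consider now the exclusion process on $\Lambda$ with $\lfloor\rho L^d\rfloor$ particles, each of which jumps at rate one to each empty neighboring site. Let $\mathcal N_t$ be the number of jumps up to time $t$, and let
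$$\Psi(s)=\lim_{L\to\infty}\lim_{t\to\infty}\frac1{tL^d}\log\mathbb E\,e^{s\mathcal N_t}.$$

\begin{corollary}\label{cor2}
Let $0<\rho<1$ and $\chi=\rho(1-\rho)$. As $s\downarrow0$, $\Psi(s)-2d\chi s$ equals
\begin{align*}
&\frac{(8\chi s)^{3/2}}{6\pi}+O\big(s^{\frac32+\frac1{40}}\big)&&\text{if }d=1,\\
&\frac4\pi\chi^2s^2\log(1/s)+O(s^2)&&\text{if }d=2,\\
&\big(3\chi+(36W-6)\chi^2\big)s^2-\frac{(24\chi s)^{5/2}}{30\pi^2}+O\big(s^{\frac52+\frac1{40}}\big)&&\text{if }d=3,
\end{align*}
where $W=\int\big(2\sum_{l=1}^3(1-\cos k_l)\big)^{-1}$.
\end{corollary}

\section{Proofs}\label{proofs}

In Subsection \ref{rep_sub} we pass to a variational problem for an exclusion process. Subsection \ref{ker_sub} constructs the pair kernel, and Subsection \ref{bg_sub} formulates the Boltzmann--Gibbs property. In Subsection \ref{id_sub} we compute the energy of any state which has this property. We verify the property for a trial state in Subsection \ref{up_sub}, and for the ground state in Subsection \ref{low_sub}. The results of Section \ref{results} are deduced in Subsection \ref{end_sub}.

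Throughout, $m$ lies in a fixed compact subset of $(-S,S)$ and $\lambda$ is small. Constants depend only on this set and on $d,S,J,K$. We write $a\lesssim a'$ for $a\le Ca'$, and $a\prec a'$ for $a\le C|\log\lambda|^Ca'$. The notation $a=\Ot(a')$ means $|a|\prec a'$. Put
$$\eps=\lambda^{d/4},\qquad \varrho=\lambda^{\min(1,d/2)},\qquad e_*=I(\theta)-\lambda^2\chi^2Q .$$
The singular term is then of order $\lambda\eps^2$, up to a logarithm. We use a parameter $\sigma\in[\lambda^{1/16},1]$, on which constants do not depend. Error terms are compared by means of
\begin{equation}\label{param}
\lambda\le\varrho\le\lambda^{1/4}\eps\le\sigma^4\eps,\qquad \eps\le\sigma^{4d}.
\end{equation}
Finite volume statements are made for $L$ large, depending on $\lambda$, $\sigma$ and $m$.

A kernel $f$ on $\Z^d$ acts by convolution, written as a product, and $|f|_q$ is its $\ell^q$ norm. In particular $(\omega H)_x=\sum_zJ(z)(H_x-H_{x+z})$. The symbol $\nabla$ stands for any difference $(\nabla_zH)_x=H_{x+z}-H_x$ with $z$ in the support of $J$ or $K$. On $\Lambda$, kernels are periodized. All our kernels are summable at fixed $\lambda$, so their norms and values on $\Lambda$ converge as $L\to\infty$. We absorb the differences in the error terms. Finally, $\la H,H'\ra=|\Lambda|^{-1}\sum_xH_xH'_x$.

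\subsection{Particle representation}\label{rep_sub}
Let $\cH_m$ be \eqref{ham} with $S^3_xS^3_y$ replaced by $(S^3_x-m)(S^3_y-m)$ in the second sum. Its lowest eigenvalue per site, over all sectors, converges to
\begin{equation}\label{legendre}
\bar e(\lambda,m)=\min_{|m'|\le S}\Big[e(\lambda,m')-\lambda K_0mm'+\frac12\lambda K_0m^2\Big].
\end{equation}
Subsections \ref{ker_sub}--\ref{low_sub} prove the following estimate.

\begin{proposition}\label{gc}
We have $\bar e(\lambda,m)=e_*+\Ot(\lambda^{1+1/32}\eps^2)$.
\end{proposition}

Realize the spin at $x$ as the symmetric subspace of $n$ spins $1/2$. These are indexed by slots $i\in\Lambda\times\{1,\dots,n\}$, and $x_i$ denotes the site of slot $i$. If $T_{ij}$ exchanges slots $i$ and $j$, then
$$\frac1S\big(S^2-\mathbf S_x\cdot\mathbf S_y\big)=\frac1n\sum_{x_i=x,\ x_j=y}(1-T_{ij}).$$
Let $\eta_i\in\{0,1\}$ indicate an up spin, and set
$$p=\frac{S+m}n,\qquad \zeta_i=\eta_i-p,\qquad \be_x=\sum_{x_i=x}\zeta_i=S^3_x-m .$$
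Note that $\chi=np(1-p)$. Let $\nu$ be the product Bernoulli measure with density $p$. Since $\nu(\eta)$ depends only on the conserved number of particles, we may regard $\cH_m$ as an operator on $L^2(\nu)$.

A \emph{bond} is a pair $\{i,j\}$ with $J(x_i-x_j)>0$. For quantities $G_{ij}=G_{ji}$ we write
$$\Av G_{ij}=\frac1{n|\Lambda|}\sum_{\{i,j\}}J(x_i-x_j)G_{ij}.$$
Let $\eta^{ij}$ be $\eta$ with the two values exchanged, and let $\psi^{ij}(\eta)=\psi(\eta^{ij})$. The energy per site of a real $\psi$ with $\nu(\psi^2)=1$ is
\begin{equation}\label{energy}
\cE(\psi)=\Av\tfrac12\nu\big[(\psi^{ij}-\psi)^2\big]+\frac\lambda2\,\mu\la\be,K\be\ra,\qquad \mu=\psi^2\nu .
\end{equation}

By a \emph{state} we mean a normalized $\psi\ge0$ which is invariant under translations and under permutations of the slots at each site. The functional \eqref{energy} has a minimizer which is a state. Indeed, the absolute value of a minimizer is a minimizer, and so is its normalized average over these symmetries. States belong to the spin $S$ subspace, so the minimum is the lowest eigenvalue per site of $\cH_m$.

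Given a state, $\|\cdot\|_q$ is the norm of $L^q(\mu)$. For a translation covariant field $H=H_x(\eta)$ we write $\|H\|_q=\|H_0\|_q$. Thus $\|fH\|_q\le|f|_1\|H\|_q$.

\subsection{The pair kernel}\label{ker_sub}
Let $g=\lambda K_0/2$, so that $\theta=4\chi g$, and let $\omega_*=\omega+\lambda^5$. Define even kernels by
$$\hat u_+=\frac{\sqrt{1+\theta/\omega_*}-1}{2\chi},\qquad \hat u_0=\frac{\lambda(\hat K_*-K_0)}{2\omega_*},\qquad u=u_++u_0 .$$
The first solves the Riccati equation
\begin{equation}\label{riccati}
\omega_*(\hat u_++\chi\hat u_+^2)=g .
\end{equation}
The Stieltjes transform of the probability measure $\beta(dr)=\frac2{\pi\theta}\sqrt{(\theta-r)/r}\,dr$ on $[0,\theta]$ gives
\begin{equation}\label{stieltjes}
\hat u_+=g\int_0^\theta\frac{\beta(dr)}{\omega_*+r}.
\end{equation}
Call a kernel \emph{substochastic} if it is nonnegative with sum at most one. As $-\omega$ generates a random walk, $r/(\omega_*+r)$ is substochastic. Hence so is the kernel $q$ with $\hat q=\int_0^\theta r(\omega_*+r)^{-1}\beta(dr)$. By \eqref{riccati} and \eqref{stieltjes},
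\begin{equation}\label{qrel}
\omega_*\hat u_+=g(1-\hat q),\qquad \chi\omega_*\hat u_+^2=g\hat q,\qquad \frac1{\hat u_+}=\frac{\omega_*}g+\chi(1-\hat q),
\end{equation}
and $0\le\hat q\le\min(1,\theta/\omega)$.

Let $P_t=e^{-t\omega}$ be the heat kernel. We split $u$ at the length $\sigma\lambda^{-1/2}$:
$$P=P_{\sigma^2/\lambda},\qquad v=u_+P,\qquad u_1=u-vP=u_+(1-P^2)+u_0 .$$
For $z$ in the support of $J$, set $a_z=u(0)-u(z)$, and let $\bar a=\sum_zJ(z)a_z=\int\omega\hat u$.

\begin{lemma}\label{kernels}
The following bounds hold:
\begin{align}
&|\nabla u|_1+|\nabla v|_1\prec\lambda^{1/2},\qquad |\nabla u|_\infty+|\nabla v|_\infty\prec\lambda,\label{k1}\\
&|\omega u_+|_1+|u_0|_1+|\nabla\nabla u_1|_1\prec\lambda,\qquad |u_+|_\infty\prec\varrho,\label{k2}\\
&|u_1|_1\prec\sigma^2,\qquad|\nabla u_1|_1\prec\sigma\lambda^{1/2},\qquad|u_1|_2\prec\sigma^{1/2}\eps,\label{k3}\\
&|P|_2^2\le|P|_\infty\lesssim\sigma^{-d}\eps^2,\qquad|\nabla P|_\infty\lesssim\lambda^{1/2}\sigma^{-d-1}\eps^2 .\label{k4}
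\end{align}
Moreover,
\begin{align}
&a_z=\lambda b_z+\Ot(\lambda\varrho),\qquad \bar a=\Ot(\lambda\varrho),\qquad \chi\bar a=I(\theta)+O(\lambda^3),\label{k5}\\
&\int\omega\hat u_0(2\hat u_++\hat u_0)=\lambda^2\int\frac{\hat K_*^2-K_0^2}{4\omega}+\Ot(\lambda^2\varrho).\label{k6}
\end{align}
\end{lemma}

\begin{proof}
By (FM), $P_t$ is the convolution of a probability kernel with the kernel of a continuous time simple random walk. The classical estimates for that walk (cf.\ \cite[Chapter 2]{LL}) give, for $j=0,1,2$,
$$|\nabla^jP_t|_1\lesssim(1+t)^{-j/2},\qquad|\nabla^jP_t|_\infty\lesssim(1+t)^{-(d+j)/2}.$$
This proves \eqref{k4}. It also gives $|\nabla\nabla\omega_*^{-1}|_1\prec1$. Since $\hat K_*-K_0$ is the symbol of $-\frac12\sum_zK_*(z)\nabla_z\nabla_{-z}$, we get $|u_0|_1\prec\lambda$.

By \eqref{stieltjes}, $u_+=\int_0^\infty\gamma(t)P_t\,dt$, where
$$0\le\gamma(t)=ge^{-\lambda^5t}\int_0^\theta e^{-rt}\beta(dr)\lesssim e^{-\lambda^5t}\min\big(\lambda,\sqrt{\lambda/t}\,\big).$$
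Integrating the heat kernel bounds gives $|\nabla u_+|_1\prec\lambda^{1/2}$, $|\nabla u_+|_\infty+|\nabla\nabla u_+|_1\prec\lambda$ and $|u_+|_\infty\prec\varrho$. These imply \eqref{k1} and \eqref{k2}.

The first two bounds in \eqref{k3} follow from $u_+(1-P^2)=\omega u_+\int_0^{2\sigma^2/\lambda}P_t\,dt$. For the third we use $\hat u_+\le g/\omega$ and $d\le3$:
$$|u_+(1-P^2)|_2^2\lesssim\int\min(\sigma^2,\lambda/\omega)^2\lesssim\sigma^{4-d}\eps^2 .$$
In all three bounds the contribution of $u_0$ is smaller, by \eqref{param}.

Next, $\int\hat q\prec\varrho$ and $\int\lambda^5/\omega_*\lesssim\lambda^{5/2}$. Since $(\hat K_*-K_0)/\omega$ is bounded,
\begin{equation}\label{k7}
\int|\omega\hat u_+-g|\prec\lambda\varrho,\qquad|\hat u_0|\lesssim\lambda,\qquad\int\Big|\hat u_0-\frac{\lambda(\hat K_*-K_0)}{2\omega}\Big|\lesssim\lambda^{7/2}.
\end{equation}
These give \eqref{k6}. As $a_z=\int(1-\cos k\cdot z)\hat u$ and $1-\cos k\cdot z\lesssim\omega$, they also give the first claim of \eqref{k5}, by \eqref{beq}. The second claim follows from $\sum Jb=0$.

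For the last claim, the function $h(t)=\frac12(\sqrt{t^2+\theta t}-t)$ is increasing and concave, with $0\le h(t)\le\min(\theta,\sqrt{\theta t})$. Hence $0\le h(\omega_*)-h(\omega)\le h(\lambda^5)\lesssim\lambda^3$, and
$$\chi\int\omega\hat u_+=\int\frac\omega{\omega_*}h(\omega_*)=\int h(\omega)+O(\lambda^3).$$
By \eqref{k7} and $\int\hat K_*=0$, we have $\chi\int\omega\hat u_0=-\theta/4+O(\lambda^3)$. Adding the two completes the proof.
\end{proof}

\subsection{A Boltzmann--Gibbs property}\label{bg_sub}
Write $\partial_lG=G|_{\eta_l=1}-G|_{\eta_l=0}$. Let $\eps\le\alpha\le4$. We say that a state satisfies ${\rm BG}(\alpha)$ if
\begin{equation}\label{BG}
|\mu(\zeta_iG)|\le\alpha\|G\|_2+3\eps^2\sum_l\|\partial_lG\|_2
\end{equation}
for every slot $i$ and every function $G$ which does not depend on $\eta_i$. We will show that the trial state and the ground state both have this property with $\alpha\prec\eps$.

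\begin{lemma}\label{conseq}
Suppose ${\rm BG}(\alpha)$ holds. Then $|\mu(\be_x)|\lesssim\alpha$ and, for every kernel $f$,
\begin{equation}\label{c1}
\mu\la\be,f\be\ra=\chi f(0)+O(\alpha|f|_1),\qquad \|f\be\|_2\lesssim\alpha|f|_1+|f|_2 .
\end{equation}
In addition,
\begin{equation}\label{c2}
\|P\be\|_2\lesssim\sigma^{-d/2}\alpha,\qquad\|u_1\be\|_2\prec\sigma^{1/2}\alpha,\qquad\|\nabla u_1\be\|_4^2\prec\lambda\sigma^{1/2}\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Taking $G=1$ and $G=\zeta_j$ gives $|\mu(\zeta_i)|\le\alpha$ and $|\mu(\zeta_i\zeta_j)|\le4\alpha$ for $j\ne i$. Since $\zeta_i^2=p(1-p)+(1-2p)\zeta_i$, the first part of \eqref{c1} follows.

Let $Y=\sum_if_i\zeta_i$, where $f_i=f(-x_i)$. Applying \eqref{BG} to $G=Y-f_i\zeta_i$ gives
$$|\mu(\zeta_iY)|\lesssim\alpha\|Y\|_2+\eps^2|f|_1+|f_i| .$$
Multiply by $|f_i|$ and sum to get $\|Y\|_2^2\lesssim\alpha|f|_1\|Y\|_2+\eps^2|f|_1^2+|f|_2^2$. This is the second part of \eqref{c1}. With Lemma \ref{kernels} it yields the first two bounds in \eqref{c2}.

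For the third, let $h=u_1\be$ and $D=\nabla_zh$. By translation invariance,
$$\|D\|_4^4=\mu\big[h_0(D_{-z}^3-D_0^3)\big]\le3\,\|h\|_2\,\|D\|_4^2\,\sup_\eta|D_{-z}-D_0| .$$
The supremum is at most $n|\nabla\nabla u_1|_1\prec\lambda$.
\end{proof}

\subsection{Completing the square}\label{id_sub}
Fix $\delta\in\{0,\sigma^2,\infty\}$. Define the smoothed density and its truncation by
$$\xi=P\be,\qquad \xi^<_x=\max\big(-\delta,\min(\xi_x,\delta)\big),\qquad\xi^>=\xi-\xi^<,$$
and set
\begin{equation}\label{Hdef}
H=u\be-v\xi^>=u_1\be+v\xi^<,\qquad H^+=H-u_0\be=u_+(\be-P\xi^>).
\end{equation}
Thus $H=u\be$ when $\delta=\infty$, and $H=u_1\be$ when $\delta=0$.

For a bond, let $\nabla_{ij}H=H_{x_i}-H_{x_j}$. Let $F_{ij}$ be the average of $\nabla_{ij}H$ over the two configurations obtained by setting $(\eta_i,\eta_j)$ equal to $(1,0)$ and to $(0,1)$. It depends on neither $\eta_i$ nor $\eta_j$. The function $X_{ij}=(\eta_i-\eta_j)F_{ij}$ changes sign under $\eta\mapsto\eta^{ij}$. Expanding the square therefore gives the exact identity
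\begin{equation}\label{square}
\cE(\psi)=\cD+\frac\lambda2\mu\la\be,K\be\ra-\Av\mu\big(e^{X_{ij}}-1\big),
\end{equation}
where
$$\cD=\Av\tfrac12\nu\big[(e^{-X_{ij}/2}\psi^{ij}-e^{X_{ij}/2}\psi)^2\big]\ge0 .$$
This is a form of the ground state substitution behind the Donsker--Varadhan formula \cite{DV}. In the two linear cases $X$ is a gradient: for an even kernel $f$,
\begin{equation}\label{gradient}
H=f\be\quad\Longrightarrow\quad X_{ij}=\phi^{ij}-\phi,\qquad\phi=-\frac12\sum_{x,y}f(x-y)\be_x\be_y .
\end{equation}
Finally, let $N=\max\|F_{ij}\|_4$, the maximum being over bonds, and let
$$\cR=g\la\be,\be\ra-\la\be,\omega H^+\ra-\chi\la H^+,\omega H^+\ra .$$

\begin{proposition}\label{master}
If a state satisfies ${\rm BG}(\alpha)$, then
$$\cE(\psi)=e_*+\cD+\mu(\cR)+\Ot\Big(\alpha N^2+N^3+\lambda\sigma^{1/2}\alpha^2+1(\delta=0)\,\lambda\sigma^{-d-1}\eps^2\Big).$$
\end{proposition}

\begin{proof}
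We write $\simeq$ for equality up to the stated error. By \eqref{param} and $\eps\le\alpha$, each of
\begin{equation}\label{negl}
\lambda\varrho\alpha,\quad\lambda^2\alpha,\quad\lambda^2\varrho,\quad\lambda^3,\quad\lambda^{3/2}\eps^2,\quad\lambda\sigma^{-2d}\eps^3,\quad\lambda^2\sigma^{-d}\alpha^2,\quad\lambda\sigma^{-2d-5}\eps^2\alpha^2
\end{equation}
is at most $\lambda\sigma\alpha^2$, and so may be dropped.

\medskip
\emph{Step 1: dependence on the two slots.} With $z=x_j-x_i$, define $\kappa_{ij}$ by
\begin{equation}\label{kappa}
\nabla_{ij}H=F_{ij}+a_z(\eta_i-\eta_j)+\kappa_{ij}.
\end{equation}
The linear part $\nabla_{ij}(u\be)$ depends on $\eta_i,\eta_j$ only through $a_z(\eta_i-\eta_j)$. So $\kappa_{ij}$ comes from $v\xi^>$ alone, and vanishes when $\delta=\infty$. Since $\xi_y^>$ is a $1$-Lipschitz function of $\xi_y$,
\begin{equation}\label{kappa1}
|\kappa_{ij}|\lesssim|\nabla v|_1|P|_\infty\prec\lambda^{1/2}\sigma^{-d}\eps^2 .
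\end{equation}

If $\eta_i\ne\eta_j$, then $2|\kappa_{ij}|$ is the size of the change in $\nabla_{ij}(v\xi^>)$ under $\eta\mapsto\eta^{ij}$. This exchange moves each $\xi_y$ by at most $|\nabla P|_\infty$. For $\delta=\sigma^2$ we have $|\nabla P|_\infty\le\delta/2$, so $\xi^>_y$ is unchanged unless $|\xi_y|\ge\delta/2$. Hence, for $\delta\in\{0,\sigma^2\}$,
$$\mu|(\eta_i-\eta_j)\kappa_{ij}|\le|\nabla v|_1|\nabla P|_\infty\,\mu(|\xi_0|\ge\delta/2)\prec\lambda\sigma^{-d-1}\eps^2\,\mu(|\xi_0|\ge\delta/2).$$
When $\delta=\sigma^2$, the probability is $O(\sigma^{-d-4}\alpha^2)$ by \eqref{c2}. In all three cases, therefore,
\begin{equation}\label{kappa2}
\mu|(\eta_i-\eta_j)\kappa_{ij}|\simeq0 .
\end{equation}
From \eqref{Hdef}, \eqref{k1} and the Lipschitz property we also have
\begin{equation}\label{Fb}
\sup_\eta|F_{ij}|+\sum_l\sup_\eta|\partial_lF_{ij}|\prec\lambda^{1/2},\qquad\sup_{l,\eta}|\partial_lF_{ij}|\prec\lambda .
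\end{equation}
In particular $|X_{ij}|\le1$, and $\mu(e^{X_{ij}}-1)\simeq\mu(X_{ij})+\frac12\mu(X_{ij}^2)$.

\medskip
\emph{Step 2: the linear term.} We use
\begin{equation}\label{mobility}
(\eta_i-\eta_j)^2=2p(1-p)+(1-2p)(\zeta_i+\zeta_j)-2\zeta_i\zeta_j .
\end{equation}
Summing over bonds gives $\Av(\eta_i-\eta_j)\nabla_{ij}H=\la\be,\omega H\ra$ and
$$\Av a_z(\eta_i-\eta_j)^2=\chi\bar a+(1-2p)\bar a\la1,\be\ra-\frac1n\la\be,J_a\be\ra,$$
where $J_a(z)=J(z)a_z$. By \eqref{k5} and Lemma \ref{conseq}, the middle term has expectation $\Ot(\lambda\varrho\alpha)$. Since $J(0)=0$, replacing $a$ by $\lambda b$ in the last term has the same cost. With \eqref{kappa} and \eqref{kappa2} we obtain
\begin{equation}\label{lin}
\frac\lambda2\mu\la\be,K\be\ra-\Av\mu(X_{ij})\simeq I(\theta)+\frac\lambda2\mu\la\be,K_*\be\ra-\mu\la\be,\omega H\ra .
\end{equation}

\medskip
\emph{Step 3: the quadratic term.} Write $F=F_{ij}$. Since $|\partial_l(F^2)|\le|\partial_lF|(2|F|+|\partial_lF|)$, \eqref{Fb} gives
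$$\sum_l\|\partial_l(F^2)\|_2\prec\lambda^{1/2}N+\lambda^{3/2}.$$
Apply \eqref{BG} to $G=F^2$ and to $G=\zeta_jF^2$. In the second case the derivative $\partial_j$ adds a term $3\eps^2N^2\le3\alpha N^2$. By \eqref{mobility},
$$\big|\tfrac12\mu(X_{ij}^2)-p(1-p)\mu(F^2)\big|\prec\alpha N^2+\eps^2\lambda^{1/2}N+\eps^2\lambda^{3/2}\simeq0,$$
where we used $\eps^2\lambda^{1/2}N\le\alpha N^2+\lambda\eps^3$.

Now square \eqref{kappa}. By \eqref{BG} with $G=F$, and $|a_z|\lesssim\lambda$,
$$|a_z\,\mu((\eta_i-\eta_j)F)|\prec\lambda\alpha N+\lambda^{3/2}\eps^2\le\alpha N^2+\lambda^2\alpha+\lambda^{3/2}\eps^2\simeq0 .$$
The terms containing $\kappa_{ij}$ are bounded by a constant times $\alpha(F^2+a_z^2)+\kappa_{ij}^2/\alpha$. Their expectation is $\simeq0$ by \eqref{kappa1} and \eqref{negl}. Also $a_z^2\mu((\eta_i-\eta_j)^2)\simeq2p(1-p)\lambda^2b_z^2$. Thus
$$\mu(F^2)\simeq\mu\big((\nabla_{ij}H)^2\big)-2p(1-p)\lambda^2b_z^2 .$$
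As $\Av(\nabla_{ij}H)^2=n\la H,\omega H\ra$ and $\Av b_z^2=\frac n2\sum_zJ(z)b_z^2$, we conclude that
\begin{equation}\label{quad}
\Av\tfrac12\mu(X_{ij}^2)\simeq\chi\,\mu\la H,\omega H\ra-\frac{\lambda^2\chi^2}n\sum_zJ(z)b_z^2 .
\end{equation}

\medskip
\emph{Step 4: removing $u_0$.} Insert $H=H^++u_0\be$ and use $\frac\lambda2\hat K_*=g+\omega_*\hat u_0$. This gives
\begin{align*}
&\frac\lambda2\la\be,K_*\be\ra-\la\be,\omega H\ra-\chi\la H,\omega H\ra\\
&\qquad=\cR-\chi\la\be,\omega u_0(2u_++u_0)\be\ra+2\chi\la\xi,\omega u_+u_0\xi^>\ra+\lambda^5\la\be,u_0\be\ra .
\end{align*}
By \eqref{k2}, the kernels in the second and third terms have $\ell^1$ norm $\Ot(\lambda^2)$. Since $|\xi^>|\le|\xi|$, the third term has expectation $\Ot(\lambda^2\sigma^{-d}\alpha^2)$. The fourth is $\Ot(\lambda^6)$. By \eqref{c1} and \eqref{k6}, the second has expectation
$$\simeq-\lambda^2\chi^2\int\frac{\hat K_*^2-K_0^2}{4\omega}.$$
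Combining this with \eqref{square}, \eqref{lin}, \eqref{quad} and \eqref{Qalt} proves the proposition.
\end{proof}

Without truncation, $\cR$ nearly vanishes by the Riccati equation. With truncation it stays nonnegative, because $q$ is substochastic.

\begin{lemma}\label{positive}
If $\delta<\infty$, then $\cR\ge\frac34g\la\xi^>,\xi^>\ra$ for every configuration. If $\delta=\infty$, then $\cR=\lambda^5\big(\la\be,u_+\be\ra+\chi\la u_+\be,u_+\be\ra\big)$.
\end{lemma}

\begin{proof}
Fix a Fourier mode, and let $w$, $t$, $r$ be the Fourier coefficients of $\be$, $\xi^<$, $\xi^>$. Then $\hat Pw=t+r$. By \eqref{Hdef} and \eqref{qrel}, the contribution of this mode to $\cR/g$ is the convex combination
$$\frac{\lambda^5}{\omega_*}|w|^2+\frac\omega{\omega_*}U,$$
where
\begin{align*}
U&=|w|^2-(1-\hat q)\Re\big(\bar w(w-\hat Pr)\big)-\hat q\,|w-\hat Pr|^2\\
&=(1+\hat q)\Re(\bar tr)+(1+\hat q-\hat q\hat P^2)|r|^2 .
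\end{align*}
If $\delta=\infty$, then $r=0$ and $U=0$, and the claim follows from \eqref{riccati}.

In general, both $U$ and $|w|^2$ are at least $(1+\hat q)\Re(\bar tr)+\frac34|r|^2$. For $U$ this is clear. For $|w|^2\ge|t+r|^2$ it follows from $|t|^2+(1-\hat q)\Re(\bar tr)+\frac14|r|^2\ge0$. Summing over modes,
$$\cR/g\ge\la\xi^<,\xi^>\ra+\la q\xi^<,\xi^>\ra+\tfrac34\la\xi^>,\xi^>\ra .$$
Now $\xi^<_x\xi^>_x=\delta|\xi^>_x|$, while $|(q\xi^<)_x|\le\delta$. So the first two terms have a nonnegative sum.
\end{proof}

\subsection{Upper bound}\label{up_sub}
Take $\sigma=\lambda^{1/16}$ and $\delta=\infty$. Let $\psi$ be the state proportional to $e^\phi$, where $\phi=-\frac12\sum_{x,y}u(x-y)\be_x\be_y$. By \eqref{gradient}, $\cD=0$.

The measure $\mu$ is a Gibbs measure whose interaction has a large $\ell^1$ norm, so it is outside the usual high temperature regime. We estimate its moments from the fact that $-1/u_+$ generates a killed random walk.

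\begin{lemma}\label{gibbs}
The field $Y=u_+\be$ satisfies $\|Y\|_4^2\prec\varrho$ and $\|Y\|_2\prec\eps$. The state $\psi$ satisfies ${\rm BG}(\alpha)$ with $\alpha\prec\eps$.
\end{lemma}

\begin{proof}
Let $Z_i=-\partial_i\phi=(u\be)_{x_i}|_{\eta_i=0}+u(0)/2$. It does not depend on $\eta_i$. By \eqref{k2}, there is a number $\varrho_1\prec\varrho$ such that $|Z_i-Y_{x_i}|\le\varrho_1$. The conditional mean of $\zeta_i$ given all other slots is $-\tau(Z_i)$, where
$$\tau(t)=p-\frac{pe^{-2t}}{1-p+pe^{-2t}} .$$
Hence, if $G$ does not depend on $\eta_i$,
\begin{equation}\label{dlr}
\mu(\zeta_iG)=-\mu(\tau(Z_i)G).
\end{equation}
For all real $t$ we have $|\tau(t)|\le\min(1,|t|)$, $t\tau(t)\ge c\min(t^2,|t|)$ and $n\tau(t)=2\chi t+O(t^2)$.

Let $B$ be the inverse of $u_+$, so that $\be=BY$. By \eqref{qrel}, $B=c_\lambda(1-\Pi)$, where $c_\lambda>0$ and $\Pi$ is substochastic.

\medskip
\emph{Fourth moment.} H\"older's inequality gives $\la\Pi Y,Y^5\ra\le\la1,Y^6\ra$, so $\la\be,Y^5\ra\ge0$. By symmetry, $\mu(\zeta_iY_{x_i}^5)\ge0$. Write $Z=Z_i$ and $M=\mu(\min(Z^6,|Z|^5))$. Then $\mu(Z^4)\le M^{2/3}+M$, and \eqref{dlr} gives
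$$cM\le\mu(\tau(Z)Z^5)=-\mu(\zeta_iZ^5)\le\mu\big(\zeta_i(Y_{x_i}^5-Z^5)\big)\lesssim\varrho_1\big(M^{2/3}+M+\varrho_1^4\big).$$
As $\varrho_1$ is small, $M\lesssim\varrho_1^3$. Thus $\mu(Z^4)\lesssim\varrho_1^2$ and $\|Y\|_4^2\prec\varrho$.

\medskip
\emph{Second moment.} For each slot $i$ at $x$, apply \eqref{dlr} to $G=Y_0-u_+(x)\zeta_i$. Summing over these slots and expanding $\tau$, we get
$$\big|\mu\big((\be_x+2\chi Y_x)Y_0\big)\big|\lesssim\big(\|Y\|_4^2+\varrho_1\big)\|Y\|_2+u_+(x).$$
The kernel $\Gamma=(B+2\chi)^{-1}$ is nonnegative with sum at most $1/(2\chi)$, and $Y=\Gamma(\be+2\chi Y)$. Multiplying the last bound by $\Gamma(x)$ and summing gives
$$\|Y\|_2^2\prec\varrho\|Y\|_2+\int\frac{\hat u_+^2}{1+2\chi\hat u_+}.$$
By \eqref{riccati}, the integrand is $O(\sqrt{\lambda/\omega_*}\,)$ and also $O(\lambda^2/\omega^2)$. Use the first bound for $|k|\le\lambda^{1/2}$ and the second elsewhere. The integral is then $\Ot(\eps^2)$, and so $\|Y\|_2\prec\eps$.

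Finally, \eqref{dlr} gives \eqref{BG} with $\alpha=\eps+\|Y\|_2+\varrho_1$.
\end{proof}

Here $H=u_1\be+P^2Y$ and $\kappa_{ij}=0$. By Lemma \ref{gibbs} and \eqref{param},
$$\|\nabla P^2Y\|_4^2\lesssim\lambda\sigma^{-2}\|Y\|_4^2\prec\lambda\sigma^2\eps .$$
With \eqref{c2} and \eqref{kappa}, this gives $N^2\prec\lambda\sigma^{1/2}\eps$, and in particular $N\prec\eps$. Lemma \ref{positive} gives $\mu(\cR)=O(\lambda^5)$. Proposition \ref{master} now shows that
\begin{equation}\label{upper}
\min\cE\le\cE(\psi)=e_*+\Ot\big(\lambda^{1+1/32}\eps^2\big).
\end{equation}

\subsection{Lower bound}\label{low_sub}
Let now $\psi$ be a state which minimizes $\cE$. Let $R=\lceil\lambda^{-1/2}\rceil$, and let $\pi_R$ be the uniform probability kernel on $\{x:|x|_\infty\le R\}$. Define
$$\mathcal M=\max_{|x_i-x_j|_\infty\le R}\nu\big[(\psi^{ij}-\psi)^2\big]^{1/2},\qquad\alpha=\eps+\mathcal M+\frac1n\|\pi_R\be\|_2 .$$
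Note that $\mathcal M\le2$ and $\alpha\le4$.

\begin{lemma}\label{gsBG}
The state $\psi$ satisfies ${\rm BG}(\alpha)$.
\end{lemma}

\begin{proof}
Let $G$ not depend on $\eta_i$. For $j\ne i$ with $|x_i-x_j|_\infty\le R$, put $G_j=G|_{\eta_j=0}$. This function is invariant under the exchange of $i$ and $j$, so
$$\big|\mu\big((\eta_i-\eta_j)G_j\big)\big|=\tfrac12\big|\nu\big[(\eta_i-\eta_j)G_j(\psi-\psi^{ij})(\psi+\psi^{ij})\big]\big|\le\mathcal M\|G_j\|_2 .$$
Since $|G-G_j|\le|\partial_jG|$, we get $|\mu((\eta_i-\eta_j)G)|\le\mathcal M\|G\|_2+3\|\partial_jG\|_2$. This also holds trivially for $j=i$. Average over all $j$ with $|x_i-x_j|_\infty\le R$. There are at least $\eps^{-2}$ of them, and the average of $\eta_i-\eta_j$ is $\zeta_i-n^{-1}(\pi_R\be)_{x_i}$. The Schwarz inequality gives \eqref{BG}.
\end{proof}

Let $\delta\in\{0,\sigma^2\}$. By \eqref{k1} and \eqref{c2},
$$\|\nabla v\xi^<\|_4^2\prec\lambda\|\xi^<\|_4^2\le\lambda\delta\|\xi\|_2\lesssim\lambda\sigma^{1/2}\alpha .$$
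Together with \eqref{Hdef}, \eqref{c2}, \eqref{kappa} and \eqref{kappa1}, this gives $N^2\prec\lambda\sigma^{1/2}\alpha$. In particular $N\prec\alpha$. Proposition \ref{master} and Lemma \ref{positive} therefore yield
\begin{equation}\label{lower}
\cE(\psi)\ge e_*+\cD+\tfrac34g\|\xi^>\|_2^2-\Ot\big(\lambda\sigma^{1/2}\alpha^2+1(\delta=0)\,\lambda\sigma^{-d-1}\eps^2\big).
\end{equation}
The number $\alpha$ depends on neither $\sigma$ nor $\delta$. We use \eqref{lower} twice, first to bound $\alpha$ and then to bound the energy.

\begin{proposition}\label{apriori}
We have $\alpha\prec\eps$.
\end{proposition}

\begin{proof}
Take $\delta=0$ and $\sigma=|\log\lambda|^{-C_0}$, with $C_0$ to be chosen large. Then $\xi^>=\xi$. Comparing \eqref{lower} with \eqref{upper},
\begin{equation}\label{excess}
\lambda^{-1}\cD+\|\xi\|_2^2\prec\sigma^{1/2}\alpha^2+\sigma^{-d-1}\eps^2 .
\end{equation}
We bound $\|\pi_R\be\|_2$ and $\mathcal M$ in terms of the left side.

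We have $|\pi_R(1-P)|_1\lesssim R^{-1}\sum_y|y|P(y)\lesssim\sigma$ and $|\pi_R(1-P)|_2\le|\pi_R|_2\le\eps$. So by \eqref{c1},
\begin{equation}\label{block}
\|\pi_R\be\|_2\le\|\pi_R\xi\|_2+\|\pi_R(1-P)\be\|_2\lesssim\|\xi\|_2+\sigma\alpha+\eps .
\end{equation}

For $\mathcal M$ we use the path argument of the two-block estimate (cf.\ \cite[Chapter 5]{KL}), with a weight. Let $\phi=-\frac12\sum_{x,y}u_1(x-y)\be_x\be_y$ and $f=\psi e^{-\phi}$. By \eqref{gradient},
$$\cD=\Av\tfrac12\nu\big[e^{\phi+\phi^{ij}}(f^{ij}-f)^2\big].$$
By translation invariance, the expectation for each single bond is $O(\cD)$.

Let $|x_i-x_j|_\infty\le R$. The exchange of $i$ and $j$ is a composition of $O(R)$ exchanges along bonds, each of which preserves $\nu$. Each changes $\phi$ by at most $C|\nabla u_1|_1\prec\sigma\lambda^{1/2}$. The oscillation of $\phi$ along the resulting path of configurations is therefore $\Ot(\sigma)$, which is at most one when $C_0$ is large. Telescoping and the Schwarz inequality give
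$$\nu\big[e^{2\phi^{ij}}(f^{ij}-f)^2\big]\lesssim R^2\cD .$$
Next,
$$\psi^{ij}-\psi=e^{\phi^{ij}}(f^{ij}-f)+(e^{\phi^{ij}-\phi}-1)\psi .$$
Here $|\phi^{ij}-\phi|$ is at most one, and also at most $|(u_1\be)_{x_i}|+|(u_1\be)_{x_j}|+2|u_1|_\infty$. Using \eqref{c2} and $|u_1|_\infty\le|u_1|_2$, we obtain
\begin{equation}\label{Mb}
\mathcal M^2\prec\lambda^{-1}\cD+\sigma\alpha^2 .
\end{equation}

By \eqref{excess}, \eqref{block} and \eqref{Mb},
$$\alpha^2\le C|\log\lambda|^C\big(\sigma^{1/2}\alpha^2+\sigma^{-d-1}\eps^2\big),$$
with $C$ independent of $C_0$. Choose $C_0>2C$. For small $\lambda$ the first term on the right is at most $\alpha^2/2$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gc}]
Apply \eqref{lower} with $\sigma=\lambda^{1/16}$ and $\delta=\sigma^2$. By Proposition \ref{apriori}, $\min\cE\ge e_*-\Ot(\lambda^{1+1/32}\eps^2)$. Combine this with \eqref{upper} and let $L\to\infty$.
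\end{proof}

\subsection{Conclusion of the proofs}\label{end_sub}
It remains to fix the magnetization and to expand $I(\theta)$.

\begin{proof}[Proof of Theorem \ref{main}]
Formula \eqref{legendre} defines $\bar e(\lambda,t)$ for all real $t$. Since $e(\lambda,\cdot)$ is convex and continuous, Legendre duality gives
$$e(\lambda,m)-\frac12\lambda K_0m^2=\sup_{t\in\R}\Phi(t),\qquad\Phi(t)=\bar e(\lambda,t)-\frac12\lambda K_0(t-m)^2,$$
and $\Phi$ is concave. Taking $t=m$ and using Proposition \ref{gc} gives the lower bound.

For the upper bound, $|I'(\theta)|\lesssim\int\min(1,\theta/\omega)\prec\varrho$. So $e_*$, as a function of the magnetization, has Lipschitz constant $\Ot(\lambda\varrho)$ on compact subsets of $(-S,S)$. Fix $c>0$ such that the intervals $[m-c,m+c]$ stay in such a subset. For $|t-m|\le c$, Proposition \ref{gc} gives
$$\Phi(t)=e_*(m)-\frac12\lambda K_0(t-m)^2+\Ot\big(\lambda\varrho|t-m|+\lambda^{1+1/32}\eps^2\big).$$
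Thus $\Phi(m\pm c)<\Phi(m)$ for small $\lambda$, and by concavity the supremum is attained in $[m-c,m+c]$. It is at most $e_*(m)+\Ot(\lambda\varrho^2+\lambda^{1+1/32}\eps^2)$. Finally, $\varrho^2\le\lambda^{1/2}\eps^2$, and lowering the exponent $1/32$ to $1/40$ absorbs the logarithms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $j(t)=\frac12(\sqrt{t^2+\theta t}-t-\theta/2)$ and $\tilde j(t)=j(t)+\theta^2/(16t)$. Then
$$|j(t)|+|tj'(t)|\lesssim\min(\theta,\theta^2/t),\qquad|\tilde j(t)|+|t\tilde j'(t)|\lesssim\min(\theta^2/t,\theta^3/t^2).$$
Replacing $\omega$ by $k\cdot Ak$ therefore changes $\int j(\omega)$ by $O(\theta^2)$. In $d=3$ it changes $\int\tilde j(\omega)$ by $O(\theta^3)$. Extending the integration to $\R^d$ has the same cost, for $j$ in $d=1$ and for $\tilde j$ in $d=3$. A linear change of variables produces the factor $(\det A)^{-1/2}$, and
$$\frac1\pi\int_0^\infty j(r^2)\,dr=-\frac{\theta^{3/2}}{6\pi},\qquad\frac1{2\pi^2}\int_0^\infty\tilde j(r^2)r^2\,dr=\frac{\theta^{5/2}}{30\pi^2}.$$
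In $d=2$ we use instead
$$\frac1{2\pi}\int_0^1j(r^2)r\,dr=-\frac{\theta^2}{64\pi}\log(1/\theta)+O(\theta^2).$$
In $d=3$ the remaining terms combine, since $\theta^2/16=\lambda^2\chi^2K_0^2/4$:
$$-\frac{\theta^2}{16}\int\frac1\omega-\lambda^2\chi^2Q=-\lambda^2\chi^2\int\frac{\hat K\hat K_*}{4\omega}.$$
The corollary now follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Take $S=1/2$, $J(z)=K(z)=1(|z|=1)$ and $m=\rho-1/2$. Then $A$ is the identity, $K_0=2d$, $K_*=K$ and $\chi=\rho(1-\rho)$. Let $\mathcal L$ be the exclusion generator. The total jump rate is
$$r=\sum_{\{x,y\}:\,|x-y|=1}\Big(\frac12-2S^3_xS^3_y\Big).$$
The limit in $t$ in the definition of $\Psi$ is $L^{-d}$ times the largest eigenvalue of the tilted generator
$$e^s(\mathcal L+r)-r=e^s\Big(\frac{\lambda d}4|\Lambda|-\cH\Big),\qquad\lambda=2(1-e^{-s}),$$
in the given sector. Therefore
$$\Psi(s)=2d\chi(e^s-1)-e^s\big(e(\lambda,m)-\lambda dm^2\big).$$
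Insert Corollary \ref{cor1} with $\theta=8d\chi s+O(s^2)$. For $d=3$, use $\int\hat K^2/\omega=\int(6-\omega)^2/\omega=36W-6$.
\end{proof}

\end{document}
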